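\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\title{Hard disks in the hyperbolic plane:\\ a phase transition for every radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

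\begin{document}
\maketitle

\begin{abstract}
The hard disk model arises from a Poisson process of congruent disks by forbidding overlaps. It is shown that in the hyperbolic plane, for every radius and every sufficiently large activity, this model has two isometry invariant Gibbs measures with different intensities. Equivalently, unit disks have a phase transition in every plane of constant negative curvature, however small the curvature is. The proof exploits a boundary effect. Periodic boundary conditions for a hyperbolic window depend on a number of parameters proportional to its area, and these parameters change the maximal number of disks by an amount of the order of the area.
\end{abstract}

\section{Introduction}

Hard disks are a basic model of a fluid whose particles interact only through their shape. We consider them in the hyperbolic plane and ask whether the radius and the activity determine the equilibrium state. At high activity the answer is negative, for each radius.

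In the Euclidean plane the model is obtained as follows. One takes a Poisson process of intensity $z>0$, called the activity, in a bounded window, and conditions on the event that the open disks of radius $r$ around its points are disjoint. Letting the window grow, with arbitrary boundary conditions, leads to the Gibbs measures of the model. For small $z$ there is only one. Simulations have long indicated a transition at higher activity \cite{AW,BK}, but to our knowledge no proof is available.

The same definitions make sense in the hyperbolic plane $\HH$ of curvature $-1$, where the model was studied from a physical point of view in \cite{MK}. The radius is now a true parameter, since disks of radius $r$ in $\HH$ correspond to unit disks in the plane of curvature $-r^2$. Uniqueness for small $z$ remains valid \cite{BL}. The first phase transition was recently established by Bowen, Michelen and Perkins \cite{BMP}. They treat suitable large radii, by comparing dense periodic packings with packings that can be approximated by factors of a Poisson process. We are not aware of an earlier result for small radii, where the geometry on the scale of the particles is almost Euclidean and the densest packings are unknown.

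Here the problem is settled for all radii. Our findings are the following.

\begin{itemize}
\item \emph{Packings of closed surfaces.} For every $r>0$, the maximal number of disks per unit area on a closed hyperbolic surface does not converge as the injectivity radius tends to infinity (Corollary \ref{cor:gap}).
\item \emph{Phase transition.} For every $r>0$ and all sufficiently large $z$ there are two isometry invariant Gibbs measures on $\HH$. Their intensities differ by at least a positive number that does not depend on $z$ (Theorem \ref{thm:main}).
\end{itemize}

The proof has a parallel in the work of Hug, Last and Schulte \cite{HLS} on hyperbolic Boolean models. They show that the boundary of a large ball contributes to densities and asymptotic covariances at the same order as its interior, and they describe this contribution by horoballs. We use periodic boundary conditions to produce different phases. A closed surface $M$ of area $|M|$ is a polygonal window with periodic boundary conditions. A flat torus of given area has two shape parameters, whereas a hyperbolic surface has
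\begin{equation}\label{eq:dim}
n=\frac{3}{2\pi}|M|,
\end{equation}
which is of the order of the number of disks. If no change of these parameters and of the positions allows the disks to grow, then their contacts carry a positive stress. The potential $\psi$ of this stress satisfies $|\nabla\psi|\le\psi$ up to a small error, and equality corresponds to horoballs. Thus $\psi$ cannot decay faster than the boundary of a ball grows, and on suitable surfaces the stress must spread over a positive fraction of the area. Such a stress fixes a positive fraction of the $n$ parameters. There are only exponentially many contact patterns, so this cannot happen for all values of the parameters. Finally, if the disks can grow, then further disks of the original size can be inserted.

Several other ingredients have predecessors. The plan of separating two invariant Gibbs measures by their intensities is that of \cite{BMP}. For the relation between Gibbs measures and finite approximations of a non-amenable group, see \cite{Shriver}. Densities of invariant and periodic hyperbolic packings are studied in \cite{BR,Bowen}. The duality between jamming and stresses is standard in rigidity theory \cite{Connelly}, and our potential is a hyperbolic form of the Airy function, or Maxwell--Cremona lifting. The rigidity estimate is a local version of the convexity of length functions on Teichm\"uller space \cite{Wolpert,Wolf}, which was applied to extremal surfaces in \cite{Bavard}. Counting in Teichm\"uller spaces of large dimension appears in \cite{FKM}. The one recent result on which the proof depends is the existence of surfaces with large systole and almost optimal spectral gap (Lemma \ref{lem:surfaces}).

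Section \ref{sec:prelim} collects definitions and quoted results. The main results are stated in Sections \ref{sec:pack} and \ref{sec:gibbs} and proved in Sections \ref{sec:proofpack} and \ref{sec:proofgibbs}. The sections in between are auxiliary. We construct stresses in Section \ref{sec:stress}, show that they are spread out in Section \ref{sec:spread}, prove the rigidity estimate in Section \ref{sec:rigid}, and bound a volume in Section \ref{sec:volume}.

\section{Surfaces, packings and Gibbs measures}\label{sec:prelim}

\subsection{The hyperbolic plane and closed surfaces}

We realize $\HH$ as the upper sheet of $\{x\in\R^3\colon\langle x,x\rangle=-1\}$, where $\langle\cdot,\cdot\rangle$ has signature $(2,1)$. The Riemannian metric is denoted by $g$ or again by $\langle\cdot,\cdot\rangle$, the distance by $d$, and the area of a set $A$ by $|A|$. We write $\BB(x,\rho)$ for a closed ball, $|\BB_\rho|$ for its area, and $\#$ for cardinality. Integrals are taken with respect to area or arc length. A function $\psi=\langle\cdot,p\rangle$ with $p\in\R^3$ is called \emph{linear}. Its gradient at $x$ is $p+\psi(x)x$, whence
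\begin{equation}\label{eq:linear}
\nabla^2\psi=\psi g,\qquad \Delta\psi=2\psi,\qquad |\nabla\psi|^2=\psi^2+\langle p,p\rangle .
\end{equation}
If $\psi>0$ and $\langle p,p\rangle=0$, the sublevel sets of $\psi$ are horoballs.

By a \emph{surface} we mean a closed, connected, oriented hyperbolic surface $M$. Its area depends only on its genus. Its systole $\sys(M)$ is the length of a shortest closed geodesic, and $\lambda_1(M)$ is the smallest positive eigenvalue of $-\Delta$. Since surface groups are residually finite, each surface has finite covers with arbitrarily large systole.

\begin{lemma}\label{lem:surfaces}
For all $\eps,s>0$ there is a surface $M$ with $\lambda_1(M)\ge\frac14-\eps$ and $\sys(M)\ge s$.
\end{lemma}

\begin{proof}
Choose $M$ according to the normalized Weil--Petersson measure and let the genus tend to infinity. The probability that $\lambda_1(M)\ge\frac14-\eps$ tends to one. This is the theorem of Anantharaman and Monk \cite{AM}, and another proof is given in \cite{HMT}. By the theorem of Mirzakhani and Petri \cite{MP}, the number of primitive closed geodesics of length at most $s$ converges in distribution to a Poisson variable with finite mean. So the probability that $\sys(M)>s$ has a positive limit.
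\end{proof}

\subsection{Deformations of a surface}\label{sec:deform}

Let $\cQ(M)$ be the space of fields $b$ of symmetric traceless endomorphisms of $TM$ that satisfy the Codazzi equation $(\nabla_vb)w=(\nabla_wb)v$. Equivalently, $\langle b\,\cdot,\cdot\rangle$ is the real part of a holomorphic quadratic differential. These fields are divergence free, and the real dimension of $\cQ(M)$ is the number $n$ in \eqref{eq:dim}. The eigenvalues of $b(x)$ are denoted by $\pm|b(x)|$, and $\cQ(M)$ is normed by $\|b\|=\max|b|$.

In the unit disk model we have $|b(\zeta)|=|\varphi(\zeta)|(1-|\zeta|^2)^2/4$ with $\varphi$ holomorphic. The subharmonicity of $|\varphi|^2$ and the Cauchy estimates give, on the universal cover,
\begin{equation}\label{eq:mean}
|b(x)|^2\le\frac{3}{4\pi\,(1-\cosh^{-6}(\rho/2))}\int_{\BB(x,\rho)}|b|^2,
\qquad |\nabla b(x)|\le C\max_{\BB(x,1)}|b|,
\end{equation}
where $C$ is an absolute constant.

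For $\|b\|<1$ put $B=I+b$ and $g_b=g(B\cdot,B\cdot)$. By the Codazzi equation, the Levi-Civita connection of $g_b$ is $B^{-1}\nabla B$. Hence $g_b$ has curvature $-1/\det B=-1/(1-|b|^2)$. Let $M_b$ be the manifold $M$ with the hyperbolic metric $e^{2u}g_b$ in the conformal class of $g_b$. With the Laplacian $\Delta_b$ of $g_b$, we have
\begin{equation}\label{eq:u}
\Delta_bu=e^{2u}-\frac1{1-|b|^2},\qquad 1\le e^{2u}\le\frac1{1-\|b\|^2},
\end{equation}
where the bounds follow from the maximum principle. In particular,
\begin{equation}\label{eq:bilip}
\text{the identity $M\to M_b$ is $(1-\|b\|)^{-1}$-bi-Lipschitz.}
\end{equation}

Let $\cT$ be the Teichm\"uller space of $M$, that is, the set of hyperbolic metrics on $M$ modulo diffeomorphisms homotopic to the identity. Its metric $d_\cT$ is the infimum of $\frac12\log K$ over $K$-quasiconformal maps homotopic to the identity.

\begin{lemma}\label{lem:bers}
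\begin{itemize}
\item[{\rm(a)}] If $\|b\|,\|b'\|\le1/2$, then $d_\cT(M_b,M_{b'})\le2\|b-b'\|$.
\item[{\rm(b)}] There is an injective $6$-Lipschitz map $\cB_M\colon\cT\to\cQ(M)$ with $\cB_M(M_b)=b$ for $\|b\|<1$.
\item[{\rm(c)}] For each $\delta>0$ there is $L>1$, independent of $M$, such that an $L$-bi-Lipschitz homeomorphism of $M$ homotopic to the identity moves no point by more than $\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
These facts are classical; see \cite[Chapters 4--6]{IT} for the background. In a conformal coordinate $b$ acts by $v\mapsto\mu\bar v$, where $\mu$ is a harmonic Beltrami coefficient with $|\mu|=|b|$, and $g_b$ is conformal to $|\dd\zeta+\mu\,\dd\bar\zeta|^2$. Thus $d_\cT(M_b,M_{b'})$ is at most the largest distance between $\mu$ and $\mu'$ in the metric $|\dd\mu|/(1-|\mu|^2)$. This gives (a).

For (b) take the Bers embedding, identifying quadratic differentials with harmonic Beltrami coefficients. It is injective and holomorphic, it satisfies $\cB_M(M_b)=b$ by the Ahlfors--Weill theorem \cite{AhlforsWeill}, and its norm is at most $3$ by the Kraus--Nehari inequality. Two points of $\cT$ at distance $t$ are the images of $0$ and $\tanh t$ under a holomorphic map from the unit disk. By the Schwarz lemma their images under $\cB_M$ have distance at most $6\tanh t\le 6t$.

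In (c), a lift to the unit disk is $L^2$-quasiconformal and fixes the unit circle pointwise. Conjugation moves any given point to $0$. Extend the map by the identity outside the disk. As $L\to1$, such maps converge uniformly to the identity, by the compactness of normalized quasiconformal maps.
\end{proof}

\subsection{Packings and Gibbs measures}

An \emph{$r$-packing} of $\HH$ is a set whose points have mutual distances at least $2r$. The space $\mathbf N_r$ of $r$-packings is compact in the vague topology. A finite subset of a surface $M$ is an $r$-packing if its preimage in $\HH$ is one. It is \emph{saturated} if no point can be added. Let $N_r(M)$ be the largest cardinality of an $r$-packing of $M$, and let
\[
\iota(r)=\sup_M\frac{N_r(M)}{|M|}\le\frac1{|\BB_r|}.
\]
Packings lift to finite covers, so the supremum is approached by surfaces with arbitrarily large systole.

The law of a random element $\xi$ of $\mathbf N_r$ is a \emph{Gibbs measure} with activity $z>0$ if, for each bounded Borel set $W$, the conditional law of $\xi\cap W$ given $\xi\setminus W$ is that of a Poisson process of intensity $z$ in $W$, conditioned to form an $r$-packing together with $\xi\setminus W$. By the Georgii--Nguyen--Zessin theorem \cite{NZ}, this is equivalent to
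\begin{equation}\label{eq:GNZ}
\E\sum_{x\in\xi}f(x,\xi\setminus\{x\})=z\,\E\int_{\HH}f(x,\xi)\,\I\{d(x,\xi)\ge2r\}\,\dd x
\end{equation}
for all measurable $f\ge0$. If the law of $\xi$ is isometry invariant, its \emph{intensity} is the mean number of points per unit area.

From now on $r>0$ is fixed. The letters $c$ and $C$ denote positive constants that depend only on $r$ and may change from line to line. They never depend on the surface.

\section{Packings of closed surfaces}\label{sec:pack}

The following theorem is the geometric core of the paper. It provides surfaces on which disks of radius $r$ cannot be more numerous than slightly larger disks are on other surfaces.

\begin{theorem}\label{thm:inflate}
For every $r>0$ there are $\eta>0$ and surfaces $M$ with arbitrarily large systole such that
\[
\frac{N_r(M)}{|M|}\le\iota(r+\eta).
\]
\end{theorem}

It is complemented by an elementary observation.

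\begin{proposition}\label{prop:strict}
The function $\iota$ is strictly decreasing on $(0,\infty)$.
\end{proposition}

Together these two statements give the next result.

\begin{corollary}\label{cor:gap}
For every $r>0$,
\[
\liminf_{\sys(M)\to\infty}\frac{N_r(M)}{|M|}<\limsup_{\sys(M)\to\infty}\frac{N_r(M)}{|M|}=\iota(r).
\]
\end{corollary}

For flat tori the two limits agree. Indeed, a torus with large systole can be almost filled with large squares, and the disks that meet their boundaries can be discarded at a negligible cost. This last step is what fails in $\HH$.

\section{Non-uniqueness of Gibbs measures}\label{sec:gibbs}

\begin{theorem}\label{thm:main}
Let $r>0$ and let $\eta$ be as in Theorem \ref{thm:inflate}.
\begin{itemize}
\item[{\rm(a)}] For every $z>0$ there is an isometry invariant Gibbs measure with intensity at most $\iota(r+\eta)$.
\item[{\rm(b)}] For all $\delta>0$ and $z>1$ there is an isometry invariant Gibbs measure with intensity at least
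\[
\iota(r+\delta)-\frac{1+\iota(r+\delta)\,\bigl|\log|\BB_\delta|\bigr|}{\log z}.
\]
\item[{\rm(c)}] There are $z_0,\gamma_0\in(0,\infty)$, depending only on $r$, such that for every $z\ge z_0$ there are two isometry invariant Gibbs measures whose intensities differ by at least $\gamma_0$.
\end{itemize}
\end{theorem}

The Gibbs measure is unique if $z|\BB_{2r}|<1$, since the Boolean model of disks with radius $r$ and intensity $z$ then has only finite clusters \cite{BL}. Hence there is a phase transition for every radius.

\begin{remark}
The constants are not uniform as $r\to0$, so nothing follows for the Euclidean plane. The theorem also does not identify the structure of the two phases. The proof is two-dimensional, because closed hyperbolic manifolds of higher dimension cannot be deformed.
\end{remark}

\section{Stresses}\label{sec:stress}

In Sections \ref{sec:stress}--\ref{sec:rigid}, $M$ is a surface with $\sys(M)\ge100(r+1)$ and $X$ is a saturated $r$-packing of $M$. Local computations are carried out in $\HH$.

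Every point of $M$ is within distance $2r$ of $X$. So the Delaunay cells of $X$ are convex polygons inscribed in circles of radius at most $2r$ (see e.g.\ \cite{DeBlois}). Subdividing them by diagonals gives a triangulation with vertex set $X$, edge set $E$ and edge lengths $\ell_e\in[2r,4r]$. Its triangles belong to a compact family of non-degenerate shapes that depends only on $r$. In particular, their angles, areas and inradii are at least $c$, the degrees are at most $C$, and $\#E\le C|M|$.

No point of a disk of radius $r$ has distance at least $2r$ from both ends of a diameter. By compactness there is $\kappa_0\in(0,\min\{1,r/10\}]$ such that, whenever $x,y\in X$ and $0<d(x,y)\le2r+\kappa_0$, the closed disk with diameter $xy$ contains no further point of $X$. Then $xy$ is a Delaunay edge. So for $0<\kappa\le\kappa_0$ the set
\[
E_\kappa=\{e\in E\colon\ell_e\le2r+\kappa\}
\]
consists of all pairs of points of $X$ at distance at most $2r+\kappa$.

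Given numbers $\psi_x\ge0$, $x\in X$, let $\psi$ be the continuous function with these values that is linear on each triangle $T$, say $\psi=\langle\cdot,p_T\rangle$ on $T$. We call $\psi$ a \emph{potential}. Let $s_T$ be the sum of its values at the vertices of $T$. By the compactness of the family of shapes,
\begin{equation}\label{eq:compare}
0\le\psi\le Cs_T\quad\text{and}\quad|\nabla\psi|\le Cs_T\quad\text{on }T,\qquad \psi\ge cs_T\quad\text{on }T^\circ,
\end{equation}
where $T^\circ$ is the disk around the incenter with half the inradius. Thus $\int\psi$, $\sum_Ts_T$ and $\sum_x\psi_x$ are comparable.

Suppose that $T$ and $T'$ share the edge $e$, and let $\nu\in\R^3$ be the unit normal of $e$ pointing into $T$. The vector $p_T-p_{T'}$ is orthogonal to both endpoints of $e$. We define the \emph{bending} $\beta_e$ by
\begin{equation}\label{eq:beta}
p_T-p_{T'}=-\beta_e\nu .
\end{equation}
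This is also the jump of $\nabla\psi$ across $e$, and it does not depend on the order of $T$ and $T'$. By \eqref{eq:compare},
\begin{equation}\label{eq:l1}
\sum_e|\beta_e|+\int|\nabla\psi|\le C\int\psi .
\end{equation}

For lengths near $(\ell_e)$, let $\theta_x$ be the sum of the angles at $x$ of the hyperbolic triangles with these side lengths. For $b\in\cQ(M)$, vectors $\Phi_x\in T_xM$, $x\in X$, and an edge $e$ from $x$ to $y$ with unit tangent field $\mathbf t$, put
\begin{equation}\label{eq:D}
D_e=\int_e\langle b\mathbf t,\mathbf t\rangle+\langle\Phi_y,\mathbf t(y)\rangle-\langle\Phi_x,\mathbf t(x)\rangle .
\end{equation}

\begin{lemma}\label{lem:ident}
Every potential $\psi$ has the following properties.
\begin{itemize}
\item[{\rm(a)}] $\sum_x\psi_x\,\partial\theta_x/\partial\ell_e=-\beta_e$ for all $e\in E$.
\item[{\rm(b)}] $\int(\langle\nabla\psi,\nabla\phi\rangle+2\psi\phi)=\sum_e\beta_e\int_e\phi$ for every Lipschitz function $\phi$ on $M$.
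\item[{\rm(c)}] $\sum_e\beta_eD_e=0$ for all $b$ and $(\Phi_x)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $T$ have vertices $x_i$, angles $\alpha_i$, and opposite sides with lengths $\ell_i$ and inward unit normals $\nu_i$, $i=1,2,3$. Differentiating the law of cosines gives
\[
\dd\alpha_1=\frac{\sinh\ell_1}{\sinh\ell_2\sinh\ell_3\sin\alpha_1}\,(\dd\ell_1-\cos\alpha_3\,\dd\ell_2-\cos\alpha_2\,\dd\ell_3).
\]
By the law of sines the first factor is $1/\langle x_1,\nu_1\rangle$, since $\langle x_1,\nu_1\rangle=\sinh\ell_2\sin\alpha_3$. Moreover $\langle\nu_1,\nu_2\rangle=-\cos\alpha_3$, and similarly for the other indices. Hence $\partial\alpha_i/\partial\ell_j=\langle\nu_i,\nu_j\rangle/\langle x_i,\nu_i\rangle$. Since $p_T=\sum_i\psi_{x_i}\nu_i/\langle x_i,\nu_i\rangle$, we get $\sum_i\psi_{x_i}\partial\alpha_i/\partial\ell_j=\langle p_T,\nu_j\rangle$. Add the contributions of the two triangles at $e$ and use \eqref{eq:beta}.

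(b) Apply Green's formula and \eqref{eq:linear} on each triangle.

(c) The jumps \eqref{eq:beta} around a vertex $x$ add up to zero. After a rotation of $T_xM$ by a right angle, this says that the outgoing unit tangents at $x$, weighted by $\beta_e$, add up to zero. So the terms containing $\Phi_x$ cancel. On each triangle, $\operatorname{div}(b\nabla\psi)=\psi\tr b=0$. The divergence theorem yields $\sum_e\beta_e\int_e\langle b\nu,\nu\rangle=0$, and $\langle b\nu,\nu\rangle=-\langle b\mathbf t,\mathbf t\rangle$.
\end{proof}

A \emph{$\kappa$-stress} of $X$ consists of a potential $\psi$ and numbers $\sigma_e\ge0$, $e\in E$, such that
\begin{equation}\label{eq:stress}
\int\psi=1,\qquad \sigma_e=0\ \text{ for }e\notin E_\kappa,\qquad\sum_e|\beta_e-\sigma_e|\le\kappa .
\end{equation}
By \eqref{eq:l1} we then have $\sum_e\sigma_e\le C$.

\begin{proposition}\label{prop:dual}
For each $\kappa\in(0,\kappa_0]$ there is $\eta>0$, depending only on $r$ and $\kappa$, with the following property. If $X$ has no $\kappa$-stress, then $\#X\le\iota(r+\eta)|M|$.
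\end{proposition}

\begin{proof}
For $v\in[-1,1]^E$ put $\dot\theta_x(v)=\sum_ev_e\,\partial\theta_x/\partial\ell_e$. Let $\tau$ be the maximum over $v$ of the smallest of the numbers $\dot\theta_x(v)$, $x\in X$, and $v_e$, $e\in E_\kappa$. By the minimax theorem and Lemma \ref{lem:ident}(a),
\[
\tau=\min_{\psi,\sigma}\max_v\sum_e(\sigma_e-\beta_e)v_e=\min_{\psi,\sigma}\sum_e|\sigma_e-\beta_e|,
\]
where $\psi_x,\sigma_e\ge0$, $\sigma$ vanishes outside $E_\kappa$, and $\sum_x\psi_x+\sum_e\sigma_e=1$. For a minimizer, \eqref{eq:l1} gives $1\le C\int\psi+\tau$. So there is $c_0\in(0,1/2]$ such that $\int\psi\ge c_0$ if $\tau\le1/2$. If we had $\tau\le c_0\kappa$, division by $\int\psi$ would produce a $\kappa$-stress. Hence $\tau>c_0\kappa$.

Take a maximizer $v$ and replace each triangle by the hyperbolic triangle with side lengths $\ell_e+tv_e$, where $t>0$ is small in terms of $r$ and $\kappa$ only. This defines a cone metric $g_t$ on $M$. Its cone angles are at least $2\pi+tc_0\kappa-Ct^2>2\pi$. The maps $\sum_ia_ix_i\mapsto\sum_ia_ix_i'$ between the cones over corresponding triangles, followed by normalization, agree along edges. They form a $(1+Ct)$-bi-Lipschitz map from $(M,g)$ to $(M,g_t)$.

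Consider two distinct vertices in the universal cover. If their original distance exceeds $2r+\kappa$, their new distance is at least $2r+\kappa/2$. Otherwise they span a lift of an edge of $E_\kappa$, whose new length is at least $2r+tc_0\kappa$. This edge is a shortest path, because the universal cover of a hyperbolic cone surface with angles at least $2\pi$ is a CAT$(-1)$ space \cite[Chapters II.4 and II.5]{BH}. Thus all new distances are at least $2(r+\eta)$, where $2\eta=\min\{\kappa/2,tc_0\kappa\}$.

It remains to remove the singularities, for which we use the argument of Ahlfors \cite{Ahlfors}. Near a cone point with angle $2\pi\alpha$, the metric $g_t$ has the form $4\alpha^2|\zeta|^{2\alpha-2}(1-|\zeta|^{2\alpha})^{-2}|\dd\zeta|^2$. So it defines a conformal structure on $M$. Write $g_t=e^{2w}g^*$ with the smooth hyperbolic metric $g^*$ of this structure. Since $\alpha>1$, we have $w\to-\infty$ at the vertices. At a maximum of $w$ we get $0\ge\Delta_{g^*}w=e^{2w}-1$. Therefore $g_t\le g^*$, and $X$ is an $(r+\eta)$-packing of the surface $(M,g^*)$, which has area $|M|$.
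\end{proof}

\section{Delocalization of stresses}\label{sec:spread}

A priori a stress might be carried by a vanishing fraction of the edges. The next result excludes this. Its proof compares two occurrences of the number $1/4$: it is the spectral gap, and it is the value of $|\nabla\sqrt\psi|^2/\psi$ for a linear function whose sublevel sets are horoballs.

\begin{proposition}\label{prop:spread}
There are $\eps_1\in(0,\kappa_0]$ and $c_1>0$, depending only on $r$, such that the following holds. If $\lambda_1(M)\ge\frac14-\eps_1$ and $(\psi,\sigma)$ is a $\kappa$-stress with $\kappa\le\eps_1$, then at least $c_1|M|$ edges satisfy $\sigma_e\ge c_1/|M|$.
\end{proposition}

We begin with the gradient bound. Put $k_T=\sqrt{\max\{\langle p_T,p_T\rangle,0\}}$. By \eqref{eq:linear},
\begin{equation}\label{eq:kT}
k_T\le|\nabla\psi|\le\psi+k_T\quad\text{on }T.
\end{equation}

\begin{lemma}\label{lem:grad}
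Every $\kappa$-stress satisfies $\sum_Tk_T\le C\kappa^{1/5}$.
\end{lemma}

\begin{proof}
For almost every unit tangent vector $(x,v)$, the geodesic ray starting from $(x,v)$ avoids the vertices and crosses edges $e_j$ at times $t_j>0$ under angles $\vartheta_j\in(0,\pi)$. Let $\phi(t)$ be the value of $\psi$ at time $t$. Between crossings $\phi''=\phi$, so that $e^{-t}(\phi+\phi')$ is constant. At $t_j$ the derivative $\phi'$ jumps by $-\beta_{e_j}\sin\vartheta_j$. As $\phi$ and $\phi'$ are bounded,
\[
\psi(x)+\partial_v\psi(x)=\sum_je^{-t_j}\beta_{e_j}\sin\vartheta_j\ge-\sum_je^{-t_j}|\beta_{e_j}-\sigma_{e_j}| .
\]
The Liouville measure $\dd x\,\dd v$ is invariant under the geodesic flow, and its flux through an edge $e$ is $4\ell_e$. Writing $a^-=\max\{-a,0\}$, we obtain
\begin{equation}\label{eq:neg}
\iint(\psi+\partial_v\psi)^-\,\dd v\,\dd x\le\sum_e4\ell_e|\beta_e-\sigma_e|\le C\kappa .
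\end{equation}

Let $\delta\in(0,1]$ and suppose that $k_T>\delta s_T$. By \eqref{eq:linear} and \eqref{eq:compare},
\[
|\nabla\psi|-\psi=\frac{k_T^2}{|\nabla\psi|+\psi}\ge c\delta^2s_T\quad\text{on }T.
\]
With a smaller $c$, it follows that $(\psi+\partial_v\psi)^-\ge c\delta^2s_T$ for all $v$ within angle $c\delta^2$ of $-\nabla\psi$. So $T$ contributes at least $c\delta^4s_T$ to the left side of \eqref{eq:neg}. Since $k_T\le Cs_T$ for all $T$ and $\sum_Ts_T\le C$, we conclude that $\sum_Tk_T\le C\delta+C\kappa\delta^{-4}$. Choose $\delta=\kappa^{1/5}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:spread}]
We first regularize $\sqrt\psi$. Let $\phi_T=\max\{1-d(\cdot,T),0\}$ and
\[
h=\frac\kappa{|M|}+\sum_Tk_T\phi_T^2,\qquad
\bar h=\frac\kappa{|M|}+\sum_Tk_T\I\{\phi_T>0\},\qquad f=\sqrt{\psi+h}.
\]
The function $f$ is positive and Lipschitz. By Lemma \ref{lem:grad}, $\int h\le\int\bar h\le C\kappa^{1/5}$. Almost everywhere, \eqref{eq:kT} gives $|\nabla\psi|\le\psi+h$, and the Cauchy--Schwarz inequality gives $|\nabla h|\le2(h\bar h)^{1/2}$. Hence $|\nabla f|\le f/2+\bar h^{1/2}$. It follows that
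\begin{equation}\label{eq:energy}
\int\chi|\nabla f|^2\le\frac14\int\chi f^2+C\kappa^{1/10}\qquad\text{for all measurable }\chi\colon M\to[0,1].
\end{equation}

Let $\lambda=\frac14-\eps_1$, which we may assume to be positive. As $\lambda\le\lambda_1(M)$, the bilinear form
\[
Q(f_1,f_2)=\int\langle\nabla f_1,\nabla f_2\rangle-\lambda\int f_1f_2+\frac\lambda{|M|}\int f_1\int f_2
\]
is positive semidefinite. Put $a=(\int f)^2/|M|$ and $t=\eps_1+\kappa^{1/10}+a$. By \eqref{eq:energy} with $\chi=1$,
\begin{equation}\label{eq:Qff}
Q(f,f)\le Ct .
\end{equation}

Now let $\chi\colon M\to[0,1]$ be a smooth function that vanishes near the edges, equals one on all disks $T^\circ$, and satisfies $|\nabla\chi|+|\Delta\chi|\le C$. Then $\int\psi\chi\ge c$ by \eqref{eq:compare}. Since $\Delta\psi=2\psi$ near the support of $\chi$,
\[
\int f\langle\nabla f,\nabla\chi\rangle=\frac12\int\langle\nabla(\psi+h),\nabla\chi\rangle=-\int\psi\chi-\frac12\int h\Delta\chi\le-c+C\kappa^{1/5}.
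\]
Together with \eqref{eq:energy} this yields $Q(f,f\chi)\le-c+Ct$. Furthermore $Q(f\chi,f\chi)\le\int|\nabla(f\chi)|^2\le C$. The Cauchy--Schwarz inequality for $Q$ and \eqref{eq:Qff} give $c-Ct\le C\sqrt t$. So $t$ is bounded from below by a positive constant that depends only on $r$, and for small $\eps_1$ the same is true of $a$. Since $\int\sqrt h\le(C\kappa^{1/5}|M|)^{1/2}$, there is $c_2=c_2(r)>0$ such that, for all sufficiently small $\eps_1$,
\begin{equation}\label{eq:sqrt}
\int\sqrt\psi\ge\int f-\int\sqrt h\ge c_2\sqrt{|M|}.
\end{equation}

Finally we pass from $\psi$ to $\sigma$. For $\delta>0$ let $E^*=\{e\colon\sigma_e\ge\delta/|M|\}$. Let $\phi$ be the minimum of $1$ and $\delta$ times the distance to the union of these edges, with $\phi=1$ if $E^*$ is empty. By Lemma \ref{lem:ident}(b), \eqref{eq:l1} and \eqref{eq:stress},
\[
2\int\psi\phi\le\delta\int|\nabla\psi|+4r\sum_{e\notin E^*}|\beta_e|\le C(\delta+\kappa).
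\]
Split the integral in \eqref{eq:sqrt} at $W=\{\phi<1\}$. The Cauchy--Schwarz inequality gives
\[
c_2\sqrt{|M|}\le\sqrt{|W|}+\sqrt{C(\delta+\kappa)|M|}.
\]
We fix $\delta$ and $\eps_1$ so small that this forces $|W|\ge c_2^2|M|/4$. As $|W|\le\#E^*\,|\BB_{1/\delta+4r}|$, the assertion follows.
\end{proof}

\section{Rigidity of stressed packings}\label{sec:rigid}

We show that a deformation which keeps the stressed edges short has to be small near these edges. Let $R=10r+3$. For $b\in\cQ(M)$ and an edge $e$ with midpoint $o_e$, put
\[
m_e=\max_{\BB(o_e,R+1)}|b| .
\]

\begin{proposition}\label{prop:rigid}
There is $\eps_2\in(0,1/2]$, depending only on $r$, with the following property. Let $(\psi,\sigma)$ be a $\kappa$-stress of $X$ with $\kappa\le\kappa_0$, and let $\|b\|\le\eps_2$. Suppose that to each $x\in X$ a point $x'$ with $d(x,x')\le\eps_2$ is assigned, such that $d_{M_b}(x',y')\le2r+\kappa$ for all $xy\in E_\kappa$. Then
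\[
\sum_e\sigma_em_e^2\le C\kappa .
\]
\end{proposition}

Let $\gamma_x\colon[0,1]\to M$ be the shortest $g$-geodesic from $x$ to $x'$, and let $P_t$ be the parallel transport along it from $x$ to $\gamma_x(t)$. We define $D_e$ by \eqref{eq:D} with
\[
\Phi_x=\int_0^1P_t^{-1}(I+b)\dot\gamma_x(t)\,\dd t .
\]
It is important that $\Phi_x$ depends only on the vertex and not on the edge.

\begin{lemma}\label{lem:convex}
If $\eps_2$ is small enough, then $d_{M_b}(x',y')\ge\ell_e+D_e+c\,m_e^2$ for each $e=xy\in E_\kappa$.
\end{lemma}

\begin{proof}
Write $\eps=\eps_2$, $m=m_e\le\eps$ and $o=o_e$. The constants in this proof do not depend on $\eps$. By the bound on the systole we may work in $\HH$. By \eqref{eq:bilip}, the shortest paths from $x'$ to $y'$ for the metrics $g_b$ and $e^{2u}g_b$ have $g$-length between $r$ and $4r$, and so they stay in $\BB(o,R)$.

\smallskip
\emph{Step 1: the conformal factor.} For small $\eps$, \eqref{eq:u} gives $u\ge0$ and $(3-\Delta_b)u\ge|b|^2$. In normal coordinates on $\BB(o,4R)$ the metric $g_b$ is uniformly positive definite and bounded in $C^1$, by \eqref{eq:mean}. We test the differential inequality with a cutoff function that equals one on $\BB(o,R+2)$ and is supported in $\BB(o,2R)$. Using \eqref{eq:mean} and the weak Harnack inequality for nonnegative supersolutions \cite[Theorem 8.18]{GT}, we obtain
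\[
m^2\le C\int_{\BB(o,R+2)}|b|^2\le C\int_{\BB(o,2R)}u\le C\min_{\BB(o,R)}u .
\]
With the distance $d_b$ of the metric $g_b$, this implies
\begin{equation}\label{eq:gain}
d_{M_b}(x',y')\ge d_b(x',y')+c\,m^2 .
\end{equation}
It therefore suffices to prove
\begin{equation}\label{eq:goal}
d_b(x',y')\ge\ell_e+D_e-C\eps m^2 .
\end{equation}

\smallskip
\emph{Step 2: a lower bound for lengths.} Take Fermi coordinates $(s,w)$ along the line through $e$, with $s$ increasing from $x$ to $y$, so that $g=\cosh^2w\,\dd s^2+\dd w^2$. The orthonormal frame $e_1=\partial_s/\cosh w$, $e_2=\partial_w$ satisfies $\nabla_{\partial_w}e_1=0$ and $\nabla_{\partial_s}e_1=-\sinh w\,e_2$. Write $be_1=b_1e_1+b_2e_2$. The forms $\omega_i=\langle(I+b)\,\cdot,e_i\rangle$ are
\[
\omega_1=(1+b_1)\cosh w\,\dd s+b_2\,\dd w,\qquad\omega_2=b_2\cosh w\,\dd s+(1-b_1)\,\dd w,
\]
and $g_b=\omega_1^2+\omega_2^2$. By the Codazzi equation,
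\[
\dd\omega_1(\partial_s,\partial_w)=\langle(I+b)\partial_w,\nabla_{\partial_s}e_1\rangle=-(1-b_1)\sinh w .
\]
Hence $\omega_1=\dd F+H\,\dd s$ with a smooth function $F$ and
\[
H(s,w)=\int_0^w(1-b_1(s,v))\sinh v\,\dd v\ge\frac{w^2}4 .
\]
Since $H$ vanishes on $e$, we have $F(y)-F(x)=\ell_e+\int_e\langle b\mathbf t,\mathbf t\rangle$. For the $g_b$-geodesic $\gamma$ from $x'$ to $y'$,
\begin{equation}\label{eq:calib}
d_b(x',y')\ge\int_\gamma\omega_1=F(y')-F(x')+J,\qquad J=\int_\gamma H\,\dd s .
\end{equation}

\smallskip
\emph{Step 3: the endpoints.} Let $w_x$ and $w_y$ be the $w$-coordinates of $x'$ and $y'$, so that $|w_x|,|w_y|\le\eps$. The function $\sinh w$ is linear and vanishes at $x$. Hence $w$ is monotone along $\gamma_x$. Write $P_te_1(x)=\cos\alpha\,e_1+\sin\alpha\,e_2$ with $\alpha(0)=0$. Then $|\alpha|\le\int_{\gamma_x}|\sinh w|\,|\dd s|\le C\eps|w_x|$ and
\[
\langle\Phi_x,\mathbf t(x)\rangle=\int_{\gamma_x}(\cos\alpha\,\omega_1+\sin\alpha\,\omega_2).
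\]
Along $\gamma_x$ we have $\int|\omega_1|\le C\eps$, $\int|\omega_2|\le C(m+|w_x|)$ and $\int H|\dd s|\le C\eps w_x^2$. Therefore
\[
|F(x')-F(x)-\langle\Phi_x,\mathbf t(x)\rangle|\le C\eps(w_x^2+m^2).
\]
The same holds at $y$, and \eqref{eq:calib} becomes
\begin{equation}\label{eq:almost}
d_b(x',y')\ge\ell_e+D_e+J-C\eps(w_x^2+w_y^2+m^2).
\end{equation}

\smallskip
\emph{Step 4: the term $J$.} The geodesic equation of $g_b$ is $\nabla_{\dot\gamma}((I+b)\dot\gamma)=0$. By \eqref{eq:mean}, the geodesic curvature of $\gamma$ with respect to $g$ is thus at most $Cm$. Parametrize $\gamma$ by $g$-arc length and let $\phi=\sinh w$ along $\gamma$. Then $|\phi''-\phi|\le Cm$ by \eqref{eq:linear}. So $\phi$ differs by at most $Cm$, in the $C^1$ norm, from the solution $\phi_0$ of $\phi_0''=\phi_0$ with boundary values $\sinh w_x$ and $\sinh w_y$.

In particular $|w|+|\dot w|\le C\eps$ along $\gamma$. Since $\dot s^2\cosh^2w+\dot w^2=1$ and $s(y')>s(x')$, it follows that $\dot s\ge1/2$. Consequently $J\ge c\int\phi^2\ge0$, and
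\[
w_x^2+w_y^2\le C\int\phi_0^2\le C\int\phi^2+Cm^2\le CJ+Cm^2 .
\]
Inserting this in \eqref{eq:almost} proves \eqref{eq:goal} for small $\eps$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
Since $\ell_e\ge2r$, Lemma \ref{lem:convex} gives $c\,m_e^2\le\kappa-D_e$ for $e\in E_\kappa$. Moreover $|D_e|\le C$ for every edge. By Lemma \ref{lem:ident}(c) and \eqref{eq:stress},
\[
c\sum_e\sigma_em_e^2\le\kappa\sum_e\sigma_e+\sum_e(\beta_e-\sigma_e)D_e\le C\kappa .\qedhere
\]
\end{proof}

\section{A volume bound}\label{sec:volume}

Let $K_M$ be the unit ball of $\cQ(M)$ for the norm $\|\cdot\|$. Let $\vol$ be Lebesgue measure on $\cQ(M)$ for the Euclidean norm given by $\|b\|_2^2=\int|b|^2$.

\begin{lemma}\label{lem:volume}
There is an absolute constant $C_0$, and for each $\alpha\in(0,1]$ a number $s_0(\alpha)$, such that the following holds. If $\sys(M)\ge s_0(\alpha)$, $A\subseteq M$ is a Borel set with $|A|\ge\alpha|M|$, and $t\in(0,1]$, then
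\[
\vol\Bigl\{b\in K_M\colon\int_A|b|^2\le t|M|\Bigr\}\le(C_0t^{\alpha/4})^n\vol(K_M).
\]
\end{lemma}

\begin{proof}
All constants in this proof are absolute. Let $q_1,\dots,q_n$ be an orthonormal basis of $\cQ(M)$ and $k(x)=\sum_i|q_i(x)|^2$, so that $\int k=n$. In an orthonormal frame at $x$ we have $|b(x)|^2=b_1(x)^2+b_2(x)^2$. Thus $k(x)$ is the sum of the squared norms of two linear functionals. By \eqref{eq:mean} and \eqref{eq:dim}, for sufficiently large systole,
\[
k(x)\le\Bigl(1+\frac\alpha2\Bigr)\frac3{2\pi}=\Bigl(1+\frac\alpha2\Bigr)\frac n{|M|}.
\]
The eigenvalues $\mu_i$ of the quadratic form $\int_A|b|^2$ lie in $[0,1]$, and
\[
\sum_i\mu_i=n-\int_{M\setminus A}k\ge n-(1-\alpha)\Bigl(1+\frac\alpha2\Bigr)n\ge\frac{\alpha n}2 .
\]
The set in question lies in the ellipsoid $\{\|b\|_2^2+t^{-1}\int_A|b|^2\le2|M|\}$. A Euclidean ball of radius $\sqrt{2|M|}=\sqrt{4\pi n/3}$ has volume at most $C^n$, and $1+\mu_i/t\ge t^{-\mu_i}$ by convexity. So the ellipsoid has volume at most
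\[
C^n\prod_i(1+\mu_i/t)^{-1/2}\le C^nt^{\alpha n/4}.
\]

It remains to show that $\vol(K_M)\ge C^{-n}$. Cover $M$ by $N\le Cn$ balls $\BB(x_j,1)$ and let $G$ be a standard Gaussian vector in $\cQ(M)$. Since $\E|G(x)|^2=k(x)\le1$, each of the events $\{\int_{\BB(x_j,2)}|G|^2\le2|\BB_2|\}$ has probability at least $1/2$. By the Gaussian correlation inequality \cite{Royen}, the centered Gaussian measure of an intersection of closed symmetric convex sets is at least the product of their measures. So all these events occur with probability at least $2^{-N}$, and then $\|G\|\le C$ by \eqref{eq:mean}. As the Gaussian density is at most one, $\vol(CK_M)\ge2^{-N}$.
\end{proof}

\section{Proofs of the results for packings}\label{sec:proofpack}

\begin{proof}[Proof of Theorem \ref{thm:inflate}]
We first fix the constants. By Proposition \ref{prop:spread} there is $\alpha=\alpha(r)\in(0,1]$ such that, under its hypotheses, the triangles having an edge with $\sigma_e\ge c_1/|M|$ cover an area of at least $\alpha|M|$. Choose $\eps=\eps(r)>0$ so small that
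\begin{itemize}
\item[(i)] $\eps\le r/10$ and $24\eps\le\eps_2$;
\item[(ii)] Lemma \ref{lem:bers}(c) holds with $L=(1-24\eps)^{-3}$ and $\delta=\eps_2/4$;
\item[(iii)] $\lambda_1(M)\ge\frac14-\frac{\eps_1}2$ and $\|a\|\le\eps$ imply $\lambda_1(M_a)\ge\frac14-\eps_1$.
\end{itemize}
Condition (iii) can be met because of \eqref{eq:bilip} and the variational description of $\lambda_1$. The number $\kappa\in(0,\eps_1]$ will be chosen at the end, depending only on $r$.

Let $s\ge\max\{100(r+1),s_0(\alpha)\}$ be arbitrary. By Lemma \ref{lem:surfaces} there is a surface $M$ with $\lambda_1(M)\ge\frac14-\frac{\eps_1}2$ and $\sys(M)\ge2s$. For $a\in\eps K_M$ the surface $M_a$ has area $|M|$ and systole at least $s$. Choose an $r$-packing $X_a$ of $M_a$ with $N_r(M_a)$ points. It is saturated. By Proposition \ref{prop:dual} it suffices to show that some $X_a$ has no $\kappa$-stress. We assume that all of them have one.

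\smallskip
\emph{Counting contact patterns.} Fix a maximal $\eps$-separated set $Y\subset M$. All $M_a$ have the same underlying manifold, so we can send each point of $X_a$ to a nearest point of $Y$ in the metric of $M$. This map is injective by (i) and \eqref{eq:bilip}. Call the image of the graph $(X_a,E_\kappa)$ the \emph{type} of $a$. A type is a graph whose vertices lie in $Y$ and whose edges join points at distance at most $10r$. Both $\#Y$ and the number of such pairs are at most $C|M|$. Hence there are at most $C_1^n$ types, where $C_1$ depends only on $r$ and not on $\kappa$.

\smallskip
\emph{Parameters of the same type.} Fix $a$ and a $\kappa$-stress $(\psi,\sigma)$ of $X_a$. Let $E^*=\{e\colon\sigma_e\ge c_1/|M|\}$, and let $A\subseteq M_a$ be the union of the triangles with an edge in $E^*$. Then $|A|\ge\alpha|M|$.

Let $\hat a$ have the same type as $a$, and put $b=\cB_{M_a}(M_{\hat a})\in\cQ(M_a)$. By Lemma \ref{lem:bers}(a) and (b), $\|b\|\le24\eps$, and $(M_a)_b$ and $M_{\hat a}$ are the same point of $\cT$. So there is an isometry $\Psi\colon M_{\hat a}\to(M_a)_b$ homotopic to the identity. Applying \eqref{eq:bilip} three times, we see that $\Psi$ is $L$-bi-Lipschitz as a self-map of $M$. By (ii) it moves points of $M$ by at most $\eps_2/4$.

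For $x\in X_a$ let $\hat x\in X_{\hat a}$ be the point with the same image in $Y$, and put $x'=\Psi(\hat x)$. Then $d_M(x,x')\le2\eps+\eps_2/4$, whence $d_{M_a}(x,x')\le\eps_2$. If $xy\in E_\kappa$, the equality of the types gives
\[
d_{(M_a)_b}(x',y')=d_{M_{\hat a}}(\hat x,\hat y)\le2r+\kappa .
\]
So Proposition \ref{prop:rigid} applies on $M_a$, and
\[
\int_A|b|^2\le C\sum_{e\in E^*}m_e^2\le C|M|\sum_e\sigma_em_e^2\le C_2\kappa|M|
\]
with $C_2=C_2(r)$. Thus every parameter of this type lies in the image of the compact set
\[
S=\Bigl\{b\in\cQ(M_a)\colon\|b\|\le\tfrac12,\ \int_A|b|^2\le C_2\kappa|M|\Bigr\}
\]
under the map $\Lambda(b)=\cB_M((M_a)_b)$. This map is $12$-Lipschitz by Lemma \ref{lem:bers}.

\smallskip
\emph{Comparison of volumes.} A maximal $\delta$-separated subset of $S$ has at most
\[
(2/\delta)^n\vol(S+\delta K_{M_a})/\vol(K_{M_a})
\]
points, and the balls of radius $12\delta$ around their images cover $\Lambda(S)$. We let $\delta\to0$ and apply Lemma \ref{lem:volume}. If $C_2\kappa\le1$, this gives
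\[
\frac{\vol(\Lambda(S))}{\vol(K_M)}\le24^n\frac{\vol(S)}{\vol(K_{M_a})}\le\bigl(24\,C_0(C_2\kappa)^{\alpha/4}\bigr)^n .
\]
The ball $\eps K_M$ is covered by at most $C_1^n$ such sets, one for each type. Taking $n$-th roots, we arrive at
\[
\eps\le24\,C_0C_1(C_2\kappa)^{\alpha/4}.
\]
None of $\eps,\alpha,C_0,C_1,C_2$ depends on $\kappa$, $s$ or $M$. So we may fix $\kappa=\kappa(r)$ for which this inequality fails. Then some $X_a$ has no $\kappa$-stress, and $N_r(M_a)\le\iota(r+\eta)|M_a|$ with the number $\eta$ of Proposition \ref{prop:dual}. Since $\sys(M_a)\ge s$ and $s$ was arbitrarily large, the proof is complete.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:strict}]
Let $r<r'$ and choose $L>2r$ with $r'(1-2r/L)\ge r$. Let $X$ be an $r'$-packing of a surface $M$. After passing to a finite cover, we may assume that $\sys(M)>4L$. A maximal $2L$-separated set $Y\subset M$ has at least $|M|/|\BB_{2L}|$ points.

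Define $\Pi\colon M\to M$ as the identity outside the balls $\BB(y,L)$, $y\in Y$. Inside such a ball, $\Pi$ keeps the polar angle and changes the radius $\rho$ to
\[
\frac L{L-2r}\max\{\rho-2r,0\}\le\rho .
\]
This map does not expand circles around $y$, and it expands rays by a factor of at most $L/(L-2r)$. Hence it is $L/(L-2r)$-Lipschitz. Each $x\in X$ has a preimage at distance at least $2r$ from $Y$. The chosen preimages have mutual distances at least $2r'(1-2r/L)\ge2r$, so together with $Y$ they form an $r$-packing. Therefore $\iota(r)\ge\iota(r')+1/|\BB_{2L}|$.
\end{proof}

\section{Proof of the phase transition}\label{sec:proofgibbs}

For a surface $M$ with $\sys(M)\ge2r$, let $\xi_{M,z}$ be a Poisson process of intensity $z$ on $M$, conditioned to be an $r$-packing.

\begin{lemma}\label{lem:limit}
If $\sys(M_j)\to\infty$ and $\E\#\xi_{M_j,z}/|M_j|\to\gamma$, then there is an isometry invariant Gibbs measure on $\HH$ with activity $z$ and intensity $\gamma$.
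\end{lemma}

\begin{proof}
The locally isometric coverings $\HH\to M_j$ form a compact quotient of the isometry group of $\HH$ by a lattice. It carries an invariant probability measure. Let $\pi_j$ have this distribution and be independent of $\xi_{M_j,z}$. Then $\xi_j=\pi_j^{-1}(\xi_{M_j,z})$ is an isometry invariant random $r$-packing with intensity $\E\#\xi_{M_j,z}/|M_j|$. Along a subsequence, $\xi_j$ converges in distribution to an isometry invariant $\xi$. Its intensity is $\gamma$, since sums of a continuous compactly supported function over a packing are bounded and continuous on $\mathbf N_r$.

Let $f$ be continuous on $\HH\times\mathbf N_r$. Suppose that, for some ball $W$, $f(x,\zeta)$ vanishes for $x\notin W$ and depends on $\zeta$ only through $\zeta\cap W$. By the Mecke formula, $\xi_{M_j,z}$ satisfies the analogue of \eqref{eq:GNZ} on $M_j$. For large $j$ the map $\pi_j$ is an isometry on the $2r$-neighborhood of $W$, so that $\xi_j$ satisfies \eqref{eq:GNZ} for this $f$. Both sides of \eqref{eq:GNZ} are expectations of bounded continuous functions on $\mathbf N_r$. For the right side this uses that $\{x\colon d(x,\zeta)=2r\}$ has area zero. Hence $\xi$ satisfies \eqref{eq:GNZ} for all such $f$. By the Stone--Weierstrass theorem these functions determine Radon measures on $\HH\times\mathbf N_r$, so \eqref{eq:GNZ} holds in general.
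\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For (a), apply Lemma \ref{lem:limit} to a subsequence of the surfaces in Theorem \ref{thm:inflate}, and use $\#\xi_{M,z}\le N_r(M)$.

For (b), consider the partition function
\[
Z_M(z)=\sum_{k\ge0}\frac{z^k}{k!}\int_{M^k}\I\{d(x_i,x_l)\ge2r\text{ for }i\ne l\}\,\dd x_1\cdots\dd x_k .
\]
Clearly $Z_M(1)\le e^{|M|}$. Moving each point of an $(r+\delta)$-packing by less than $\delta$ gives an $r$-packing, whence $Z_M(z)\ge(z|\BB_\delta|)^{N_{r+\delta}(M)}$. The function $t\mapsto\log Z_M(e^t)$ is convex, and its derivative at $\log z$ is $\E\#\xi_{M,z}$. For $z>1$ it follows that
\[
\E\#\xi_{M,z}\ge\frac{\log Z_M(z)-\log Z_M(1)}{\log z}\ge N_{r+\delta}(M)-\frac{|M|+N_{r+\delta}(M)\bigl|\log|\BB_\delta|\bigr|}{\log z}.
\]
Choose surfaces with $\sys(M_j)\to\infty$ and $N_{r+\delta}(M_j)/|M_j|\to\iota(r+\delta)$, and apply Lemma \ref{lem:limit} to a subsequence.

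For (c), take $\delta=\eta/2$ and $\gamma_0=\frac12\bigl(\iota(r+\eta/2)-\iota(r+\eta)\bigr)$, which is positive by Proposition \ref{prop:strict}. For all sufficiently large $z$ the error term in (b) is at most $\gamma_0$. The measures from (a) and (b) then have intensities that differ by at least $\gamma_0$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Ahlfors} L.~V.~Ahlfors. An extension of Schwarz's lemma. \emph{Trans. Amer. Math. Soc.} 43 (1938), 359--364.

\bibitem{AhlforsWeill} L.~V.~Ahlfors and G.~Weill. A uniqueness theorem for Beltrami equations. \emph{Proc. Amer. Math. Soc.} 13 (1962), 975--978.

\bibitem{AW} B.~J.~Alder and T.~E.~Wainwright. Phase transition in elastic disks. \emph{Phys. Rev.} 127 (1962), 359--361.

\bibitem{AM} N.~Anantharaman and L.~Monk. Friedman--Ramanujan functions in random hyperbolic geometry and application to spectral gaps II. arXiv:2502.12268.

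\bibitem{Bavard} C.~Bavard. Systole et invariant d'Hermite. \emph{J. Reine Angew. Math.} 482 (1997), 93--120.

\bibitem{BK} E.~P.~Bernard and W.~Krauth. Two-step melting in two dimensions: first-order liquid-hexatic transition. \emph{Phys. Rev. Lett.} 107 (2011), 155704.

\bibitem{BL} S.~Betsch and G.~Last. On the uniqueness of Gibbs distributions with a non-negative and subcritical pair potential. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 59 (2023).

\bibitem{Bowen} L.~Bowen. Periodicity and circle packing in the hyperbolic plane. arXiv:math/0304344.

\bibitem{BMP} L.~Bowen, M.~Michelen and W.~Perkins. A phase transition for the hard sphere model on the hyperbolic plane. arXiv:2607.23873.

\bibitem{BR} L.~Bowen and C.~Radin. Densest packing of equal spheres in hyperbolic space. \emph{Discrete Comput. Geom.} 29 (2003), 23--39.

\bibitem{BH} M.~R.~Bridson and A.~Haefliger. \emph{Metric Spaces of Non-Positive Curvature}. Springer, 1999.

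\bibitem{Connelly} R.~Connelly. Rigidity of packings. \emph{European J. Combin.} 29 (2008), 1862--1871.

\bibitem{DeBlois} J.~DeBlois. The Delaunay tessellation in hyperbolic space. \emph{Math. Proc. Cambridge Philos. Soc.} 164 (2018), 15--46.

\bibitem{FKM} A.~Fletcher, J.~Kahn and V.~Markovic. The moduli space of Riemann surfaces of large genus. \emph{Geom. Funct. Anal.} 23 (2013), 867--887.

\bibitem{GT} D.~Gilbarg and N.~S.~Trudinger. \emph{Elliptic Partial Differential Equations of Second Order}. Second edition, Springer, 1983.

\bibitem{HMT} W.~Hide, D.~Macera and J.~Thomas. Spectral gap with polynomial rate for Weil--Petersson random surfaces. arXiv:2508.14874.

\bibitem{HLS} D.~Hug, G.~Last and M.~Schulte. Boolean models in hyperbolic space. arXiv:2408.03890.

\bibitem{IT} Y.~Imayoshi and M.~Taniguchi. \emph{An Introduction to Teichm\"uller Spaces}. Springer, 1992.

\bibitem{MP} M.~Mirzakhani and B.~Petri. Lengths of closed geodesics on random surfaces of large genus. \emph{Comment. Math. Helv.} 94 (2019), 869--889.

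\bibitem{MK} C.~D.~Modes and R.~D.~Kamien. Hard disks on the hyperbolic plane. \emph{Phys. Rev. Lett.} 99 (2007), 235701.

\bibitem{NZ} X.~X.~Nguyen and H.~Zessin. Integral and differential characterizations of the Gibbs process. \emph{Math. Nachr.} 88 (1979), 105--115.

\bibitem{Royen} T.~Royen. A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions. \emph{Far East J. Theor. Stat.} 48 (2014), 139--145.

\bibitem{Shriver} C.~Shriver. Free energy, Gibbs measures, and Glauber dynamics for nearest-neighbor interactions. \emph{Comm. Math. Phys.} 398 (2023).

\bibitem{Wolf} M.~Wolf. The Weil--Petersson Hessian of length on Teichm\"uller space. \emph{J. Differential Geom.} 91 (2012), 129--169.

\bibitem{Wolpert} S.~A.~Wolpert. Geodesic length functions and the Nielsen problem. \emph{J. Differential Geom.} 25 (1987), 275--296.

\end{thebibliography}
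\end{document}
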